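# Normality of nilpotent orbit closures in types $E_7$ and $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which nilpotent orbits in $E_7$ and $E_8$ have normal closure. This confirms Broer's conjectural list and completes the classification of normal nilpotent orbit closures in complex simple Lie algebras. Two tools from birational geometry do most of the work. The closure of a codimension two leaf of a symplectic variety is normal as soon as it is normal in codimension two. Many other orbit closures are log canonical centres of larger ones.

## 1. Introduction

Kostant [Ko] proved in 1963 that the nilpotent cone of a complex simple Lie algebra is normal. The question of which other nilpotent orbit closures are normal has been answered:

- in the classical types, by Kraft–Procesi [KP1, KP2] and Sommers [So2];
- in $G_2$, by Levasseur–Smith [LS] and Kraft [Kr];
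- in $F_4$, by Broer [Br4];
- in $E_6$, by Sommers [So1].

Types $E_7$ and $E_8$ remained open. Building on [BS] and [Ri], Broer [Br3, §7] gave a list of non-normal orbit closures, which was conjectured to be complete (see [FJLS, §1] and [AM, §3]). Normality was known for some of the largest orbits [Br2] and for some small ones, including the spherical orbits [He, BGM]. Sommers [So1] reported that his method handles many further orbits but not all, and four cases are announced in [FJLS]. Fu, Juteau, Levy and Sommers [FJLS] determined the generic singularities of all orbit closures, in ten cases only up to normalization.

**Theorem 1.** *A nilpotent orbit in $E_7$ or $E_8$ has normal closure if and only if it is not in the following list.*

**$E_7$:** $D_6(a_1)$, $D_6(a_2)$, $A_5''$, $A_4$, $A_3+A_2$, $D_4(a_1)+A_1$, $A_3+2A_1$, $(A_3+A_1)'$, $(A_3+A_1)''$, $A_3$.

**$E_8$:** $E_7(a_1)$, $E_7(a_2)$, $D_7(a_1)$, $E_7(a_3)$, $E_6$, $D_6$, $E_6(a_1)$, $E_7(a_4)$, $D_6(a_1)$, $A_6$, $D_5+A_1$, $E_7(a_5)$, $E_6(a_3)+A_1$, $D_6(a_2)$, $D_5(a_1)+A_2$, $A_5+A_1$, $D_5$, $E_6(a_3)$, $D_4+A_2$, $D_5(a_1)+A_1$, $A_5$, $D_5(a_1)$, $D_4+A_1$, $A_4$, $A_3+A_2$, $A_3+2A_1$, $D_4$, $D_4(a_1)$, $A_3+A_1$, $2A_2+A_1$, $A_3$.

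*Thus 35 of the 45 orbit closures in $E_7$ are normal, and 39 of the 70 in $E_8$.*

The new part is the normality of every orbit closure outside the list. By [Pa], all these varieties are Gorenstein with rational singularities.

Theorem 1 also settles the six slices in $E_8$ that [FJLS] expected, but could not prove, to be normal. They are the following du Val singularities:

- $D_4$ for $(E_8(b_5),E_8(a_6))$, $(D_7,E_8(a_6))$ and $(E_6+A_1,E_8(b_6))$;
- $A_2$ for $(A_7,D_7(a_2))$ and $(E_6(a_1)+A_1,D_7(a_2))$;
- $A_3$ for $(D_7(a_2),D_5+A_2)$.

One ingredient is a general result on symplectic varieties in the sense of Beauville. It is analogous to the codimension two criterion of [KP2].

**Theorem 2.** *Let $X$ be a symplectic variety, and let $Z$ be an irreducible component of its singular locus of codimension $2$. If the non-normal locus of $Z$ has codimension at least $3$ in $Z$, then $Z$ is normal.*

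We prove Theorem 1 by descending the closure order. Theorem 2 turns the local results of [FJLS] into global ones (§3). Most steps of larger codimension use log canonical centres (§4). The remaining steps use the cohomological method of Broer and Sommers (§§5–7). No new computer calculation is needed.

## 2. Conventions and quoted results

Let $G$ be simply connected of type $E_7$ or $E_8$, with Lie algebra $\mathfrak g$. We use Bourbaki's numbering: the diagram is the chain $1,3,4,5,\dots$, with $2$ attached to $4$. Roots have square length $2$, and we identify weights with coweights.

Dimensions, weighted Dynkin diagrams, component groups, the closure order and induced orbits are taken from [CM], [dGE] and [FJLS]. An orbit is *unlisted* if it is not in the list of Theorem 1. We write $O\rightsquigarrow O'$ for the statement "if $\overline O$ is normal, then so is $\overline{O'}$".

Let $\mathfrak n$ be the sum of the positive root spaces and $B$ the corresponding Borel subgroup. For a set $I$ of nodes, $P_I\supset B$ is the parabolic subgroup whose Levi factor omits the nodes in $I$. Its nilradical is $\mathfrak n_I$, and $Y_I=G\times^{P_I}\mathfrak n_I=T^*(G/P_I)$.

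Put $\mathcal L_\mu=G\times^B\mathbb C_{-\mu}$, so that dominant weights give nef line bundles. A monomial $\prod x_\beta$ in root coordinates has *weight* $\sum\beta$. A semi-invariant of weight $\mu$ then defines a divisor with ideal sheaf $\mathcal L_\mu$.

We abbreviate "log canonical" to lc. Boundaries may contain multiples of ideals. Replacing an ideal by the average of many general members changes neither the lc property nor the lc centres.

We use the following published results.

**(Q1)** The listed orbit closures are not normal [Br3, §7]. Every unlisted orbit closure is unibranch at all of its points [BS, §5]. Both statements are tabulated in [AM, §3.3], where one occurrence of $2A_2+A_1$ is misprinted.

**(Q2)** The following orbits have normal closure [Ko, Br2, He].

- In $E_7$: $E_7$, $E_7(a_1)$, $E_7(a_2)$, $E_7(a_3)$, $E_6$, $E_6(a_1)$, $(3A_1)''$, $2A_1$, $A_1$, $0$.
- In $E_8$: $E_8$, $E_8(a_1)$, $E_8(a_2)$, $E_8(a_3)$, $E_8(a_4)$, $2A_1$, $A_1$, $0$.

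**(Q3)** The transverse slices at minimal degenerations are as shown in the graphs of [FJLS]. We do not use the entries that rest on the four announced cases.

**(Q4)** Any union of lc centres of an lc pair with effective boundary is seminormal (Ambro; Fujino [Fu, Theorem 9.1]).

**(Q5)** The following log canonical thresholds are read off from the known $b$-functions of prehomogeneous vector spaces ([Ki, Appendix]; see also [Uk]). Here $n$ stands for $\mathbb C^n$, and $Q_n$ is a nondegenerate quadratic space of dimension $n$.

| Basic relative invariant | Threshold |
|---|---|
| determinant; Gram determinant on $m\otimes Q_n$ with $m<n$ | $1$ |
| $\Lambda^37$ (degree 7); $\Lambda^25\otimes3$ (degree 15); half-spin module $32$ (degree 4) | $1$ |
| $3\otimes3\otimes2$ and $\Lambda^26\otimes2$ (degree 12) | $5/6$ |
| $\Lambda^25\otimes4$ (degree 40) | $2/3$ |

A seminormal complex variety with bijective normalization is normal. So by (Q1), **a seminormal unlisted orbit closure is normal**.

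**Lemma 2.1.** *Let $\overline O$ be normal and let $\pi:Y\to\overline O$ be a resolution. Let $F\subset Y$ be a closed seminormal subscheme with $H^1(Y,\mathcal I_F)=0$ and $\pi(F)=\overline{O'}$, where $O'$ is unlisted. Then $\overline{O'}$ is normal.*

*Proof.* The map $\mathbb C[\overline O]=H^0(\mathcal O_Y)\to H^0(\mathcal O_F)$ is onto, so $\mathbb C[\overline{O'}]=H^0(\mathcal O_F)$. The ring of global functions on a seminormal scheme is seminormal. ∎

## 3. Leaves of codimension two

Write $A(D)$ for the log discrepancy of a prime divisor $D$ over a symplectic variety $X$.

**Lemma 3.1.** *The centre of $D$ on $X$ has codimension at most $2A(D)$.*

*Proof.* Realize $D$ on a resolution, and let $Z$ be its centre, of codimension $c$. At a general point of $D$, the restriction to $D$ of the extended symplectic form $\omega$ is pulled back from $Z$ [Ka, Lemma 2.9]. So $\omega$ has rank at most $\dim Z+2$ along $D$, and its Pfaffian vanishes along $D$ to order at least $(c-2)/2$. This order is $A(D)-1$. ∎

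*Proof of Theorem 2.* We may assume that $X$ is affine. It has a du Val singularity at the generic point of $Z$, so some divisor $E$ with $A(E)=1$ has centre $Z$. By [BCHM, Corollary 1.4.3] there is a projective crepant birational morphism $\pi:Y\to X$, with $Y$ $\mathbb Q$-factorial, whose only exceptional divisor is $E$.

Choose an effective divisor $D\sim-E$, and run the $(K_Y+\epsilon D)$-MMP with scaling over $X$ [BCHM]. Each contracted curve $C$ has $E\cdot C>0$, so $E$ is never contracted. We may therefore assume that $-E$ is $\pi$-nef. Kawamata–Viehweg vanishing gives $H^1(Y,\mathcal O(-E))=0$, and hence
$$\mathbb C[Z]=H^0(E,\mathcal O_E).$$
Since $Y$ is klt and $E$ is $\mathbb Q$-Cartier, $E$ is Cohen–Macaulay [KM, Corollary 5.25].

Let $T\subset E$ be a prime divisor. At the generic point of $T$, the variety $Y$ is smooth or du Val. So $T$ is the centre of a divisor of log discrepancy at most $2$. By Lemma 3.1, $\pi(T)$ has codimension at most $4$ in $X$, that is, at most $2$ in $Z$.

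Let $Z^\circ$ be the normal locus of $Z$. We have shown that $E\setminus\pi^{-1}(Z^\circ)$ has codimension at least $2$ in $E$. A regular function on the normalization of $Z$ is regular on $Z^\circ$. Its pullback extends to $E$, because $E$ is $S_2$. It therefore lies in $\mathbb C[Z]$. ∎

The singular locus of an orbit closure is its boundary, and all orbits have even dimension. So we obtain:

**Corollary 3.2.** *Let $O'$ have codimension $2$ in $\overline O$. If all two-dimensional Slodowy slices of $\overline{O'}$ are normal, then $O\rightsquigarrow O'$.*

## 4. Orbit closures as log canonical centres

### 4.1. The criterion

Let $X=\overline O$ be normal. Let $h$ be the dominant characteristic of $O$, with grading $\mathfrak g=\bigoplus\mathfrak g_j$, parabolic subgroup $P$ and Levi factor $L$. Let
$$\pi:Y=G\times^P\mathfrak g_{\ge2}\to X$$
be the Jacobson–Morozov resolution. Any $L$-stable divisor or ideal on $\mathfrak g_2$ induces one on $Y$, with the same singularities.

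By [Pa], $K_{Y/X}=\operatorname{div}p$, where $p(x)$ is the Pfaffian of the form $(x,[\cdot,\cdot])$ on $\mathfrak g_{-1}$. The weight $\kappa$ of $p$ is the sum of the roots of $\mathfrak g_1$. We also allow $h=2\sum_{i\in I}\omega_i$ whenever $Y_I\to X$ is birational. In that case $p=1$ and $\kappa=0$.

An irreducible $L$-submodule $W\subset\mathbb C[\mathfrak g_2]$ has *type* $\mu$ if $W^*$ has highest weight $\mu$. Consider
$$\Delta=\sum c_iE_i+c\,W,\qquad \lambda=\kappa+\sum c_i\mu_i+c\mu .$$
Here $E_i=\operatorname{div}f_i$ for semi-invariants $f_i$ of weight $\mu_i$, and $W$ stands for the ideal it generates. The coefficients are rational. We require $c\ge0$ and $\operatorname{div}p+\sum c_iE_i\ge0$, but the $c_i$ may be negative.

**Proposition 4.1.** *Suppose that $(\mathfrak g_2,\Delta)$ is lc and that $\lambda$ is dominant. Then an orbit closure $\overline{O'}\subsetneq X$ is seminormal in each of the following cases.*

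1. *It is the image of an lc centre of $(Y,\Delta)$.*
2. *Its dominant characteristic $h'$ satisfies $(\lambda,h-h')=\dim O-\dim O'$.*

*Proof.* Take $N$ sufficiently divisible. The $Nc$-th Cartan power of $W$ is spanned by the $Nc$-th powers of the extremal vectors of $W$, and these vectors span $W$. So its ideal has the same integral closure as the ideal $W^{Nc}$. Multiplying it by $p^N\prod f_i^{Nc_i}$ gives an irreducible module $W'\subset\mathbb C[\mathfrak g_2]$ of type $N\lambda$ and degree $d=N(\lambda,h)/2$.

Since $\lambda$ is dominant, $W'^*$ is the subspace of the irreducible $G$-module $V_{N\lambda}$ fixed by the unipotent radical of $P$. Evaluation $\mathfrak g_{\ge2}\to\mathfrak g_2\to W'^*\subset V_{N\lambda}$ is thus $P$-equivariant. It defines a $G$-map $Y\to V_{N\lambda}$. Since $X$ is normal, this descends to a map $\phi:X\to V_{N\lambda}$, homogeneous of degree $d$.

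Let $\mathfrak a$ be the ideal generated by the components of $\phi$. Then $(Y,\Delta)$ is crepant to $(X,\frac1N\mathfrak a)$. So the latter pair is lc, and (1) follows from (Q4).

For (2), let $S$ be the Slodowy slice of $X$ at $e'\in O'$, of dimension $2m$. The map $G\times S\to X$ is smooth, and the action $t\cdot x=t^2\operatorname{Ad}(t^{-h'})x$ contracts $S$ to $e'$. The symplectic form of $S$ has weight $2$ [GG], so a generator of its canonical sheaf has weight $2m$. Hence the lowest-weight valuation $v$ of $\mathbb C[S]$, which is centred at $e'$, has log discrepancy $2m$.

A component of $\phi$ in the $j$-eigenspace of $h'$ has weight $2d-j$ on $S$, and $j\le N(\lambda,h')$. Therefore
$$\tfrac1Nv(\mathfrak a)\ge(\lambda,h-h')=2m.$$
So $e'$ is an lc centre on $S$, and $\overline{O'}$ is an lc centre on $X$. Apply (Q4). ∎

Besides (Q5), we use three elementary rules to check that a pair is lc.

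- **(P)** A sum of lc boundaries in disjoint sets of variables is lc.
- **(H)** A homogeneous boundary on $\mathbb C^n$, possibly depending on parameters, is lc if it is lc away from $0$ and has total degree at most $n$. To see this, blow up $0$.
- **(C)** *Castling.* Write $x\in\operatorname{Hom}(\mathbb C^n,\mathbb C^N)$ as $\iota g$, with $\iota$ the inclusion of an $n$-plane and $g$ a square matrix. This defines a proper birational map from a vector bundle over $\operatorname{Gr}(n,N)$, with relative canonical divisor $(N-n)\operatorname{div}\det g$. Each maximal minor of $x$ becomes $\det g$ times a Plücker coordinate. So a boundary of total degree at most $N-n+1$ in the maximal minors is lc if it is lc on the Grassmannian.

### 4.2. The data

In Table 1, rows (a)–(i) are in $E_8$ and rows (j)–(n) are in $E_7$. Except in rows (a) and (c), $f_i$ is the basic invariant of the $i$-th summand of $\mathfrak g_2$. This is a coordinate or one of the invariants in (Q5). Each weight $\mu_i$ or $\kappa$ is a character of $L$, so it is determined by the degrees of the invariant or by the dimensions of the summands of $\mathfrak g_1$.

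In row (a), the map $Y_4\to\overline{A_6+A_1}$ is birational because the centralizers in this orbit are connected.

**Table 1.**

| | $O$ | $h$ | $\mathfrak g_2$ | $\mu_1;\ \mu_2$ | $\kappa$ |
|---|---|---|---|---|---|
| a | $A_6+A_1$ | $2\omega_4$ | $2\otimes3\otimes5$ | | $0$ |
| b | $E_8(a_7)$ | $2\omega_5$ | $\Lambda^25\otimes4$ | $2\omega_5$ | $0$ |
| c | $A_4+2A_1$ | $\omega_4+\omega_8$ | $(3^*\otimes Q_6)\oplus(2\otimes3)$ | $\omega_4-3\omega_8;\ 2\omega_8$ | $\mu_1+\mu_2$ |
| d | $A_3+A_2+A_1$ | $\omega_4$ | $\Lambda^25\otimes3$ | $\omega_4$ | $\mu_1$ |
| e | $D_4(a_1)+A_1$ | $\omega_2+\omega_7$ | $1\oplus(\Lambda^26\otimes2)$ | $\omega_2-\omega_7;\ 2\omega_7$ | $4\mu_1+\mu_2$ |
| f | $2A_2+2A_1$ | $\omega_5$ | $5\otimes Q_6$ | $\omega_5$ | $2\mu_1$ |
| g | $A_2+3A_1$ | $\omega_3$ | $\Lambda^37$ | $\omega_3$ | $3\mu_1$ |
| h | $A_2+2A_1$ | $\omega_6$ | $3\otimes Q_{10}$ | $\omega_6$ | $4\mu_1$ |
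| i | $A_2+A_1$ | $\omega_1+\omega_8$ | $1\oplus32$ | $\omega_1-\omega_8;\ 2\omega_8$ | $10\mu_1+3\mu_2$ |
| j | $A_3+A_2+A_1$ | $2\omega_5$ | $\Lambda^25\otimes3$ | $2\omega_5$ | $0$ |
| k | $D_4(a_1)$ | $2\omega_3$ | $\Lambda^26\otimes2$ | $2\omega_3$ | $0$ |
| l | $2A_2+A_1$ | $\omega_3+\omega_6$ | $1\oplus\mathrm{Mat}_4$ | $\omega_3-\omega_6;\ \omega_6$ | $2\mu_1+2\mu_2$ |
| m | $A_2+2A_1$ | $\omega_4$ | $3\otimes Q_6$ | $\omega_4$ | $2\mu_1$ |
| n | $A_2+A_1$ | $\omega_1+\omega_6$ | $1\oplus(2\otimes Q_8)$ | $\omega_6-\omega_1;\ 2\omega_1$ | $4\mu_1+2\mu_2$ |

Since $L$ has a dense orbit in $\mathfrak g_2$, the last column expresses $p$ as a monomial in the $f_i$.

**Proposition 4.2.** *In each row of Table 2 we have $O\rightsquigarrow O'$. Moreover, $A_4+2A_1\rightsquigarrow A_4+A_1$ in $E_8$.*

**Table 2.**

| | $\Delta$ | $\lambda$ | $O'$ | $h'$ | $\dim O-\dim O'$ |
|---|---|---|---|---|---|
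| a | $W_a$ | $\omega_1$ | $E_8(a_7)$ | $2\omega_5$ | 4 |
| b | $\frac23E_1$ | $\frac43\omega_5$ | $A_4+A_3$ | $\omega_4+\omega_7$ | 8 |
| b | $\frac23E_1$ | $\frac43\omega_5$ | $A_4+A_2+A_1$ | $\omega_3+\omega_6$ | 12 |
| c | $E_2-E_1$ | $4\omega_8$ | $2A_3$ | $\omega_1+\omega_5$ | 4 |
| c | $E_2-E_1$ | $4\omega_8$ | $D_4(a_1)+A_2$ | $2\omega_2$ | 8 |
| d | $E_1$ | $2\omega_4$ | $D_4(a_1)+A_1$ | $\omega_2+\omega_7$ | 6 |
| f | $E_1$ | $3\omega_5$ | $2A_2$ | $2\omega_1$ | 12 |
| g | $E_1$ | $4\omega_3$ | $A_2+2A_1$ | $\omega_6$ | 8 |
| h | $E_1$ | $5\omega_6$ | $A_2+A_1$ | $\omega_1+\omega_8$ | 10 |
| i | $E_2-10E_1$ | $8\omega_8$ | $4A_1$ | $\omega_2$ | 8 |
| i | $E_1+5W_i$ | $6\omega_1+5\omega_2$ | $A_2$ | $2\omega_8$ | 22 |
| j | $E_1$ | $2\omega_5$ | $D_4(a_1)$ | $2\omega_3$ | 6 |
| l | $E_1+E_2$ | $3\omega_3$ | $2A_2$ | $2\omega_6$ | 6 |
| l | $E_1+E_2$ | $3\omega_3$ | $A_2+3A_1$ | $2\omega_2$ | 6 |
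| m | $E_1$ | $3\omega_4$ | $A_2+A_1$ | $\omega_1+\omega_6$ | 6 |
| n | $E_1+E_2$ | $\omega_1+5\omega_6$ | $4A_1$ | $\omega_2+\omega_7$ | 6 |
| n | $E_1+E_2$ | $\omega_1+5\omega_6$ | $A_2$ | $2\omega_1$ | 10 |

*Proof.* In each row, $\lambda$ is dominant and $O'$ is unlisted. The inverse Cartan matrix shows that $(\lambda,h-h')$ equals the last entry. By Proposition 4.1(2), it remains to check that $\Delta$ is lc. This follows from (Q5) and (P), except in the following three cases.

*Row (a).* View $x$ as a map $\mathbb C^5\to\mathbb C^2\otimes\mathbb C^3$. Its six maximal minors form a $2\times3$ matrix, and $W_a$ is the span of the three $2\times2$ minors of that matrix. Since $W_a$ has dimension $3$ and degree $10$, its type is $\omega_1$. It cuts out the smooth Segre variety in $\operatorname{Gr}(5,6)$, so it is lc by (C).

*Row (c).* Write an element of $\mathfrak g_2$ as a pair $b:\mathbb C^3\to Q_6$ and $a:\mathbb C^2\to\mathbb C^3$. Then $f_1$ and $f_2$ are the Gram determinants of $b$ and of $ba$. The polynomial $f_2$ has degree $2$ in the maximal minors of $a$. For injective $a$, the map $b\mapsto ba$ is smooth. So $E_2$ is lc by (C).

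*Row (i).* Let $W_i$ be the span of the partial derivatives of the quartic $f_2$. Its type is $\omega_2-\omega_1+\omega_8$. By (H), and since $15\le32$, it suffices to show that $5W_i$ is lc away from $0$. By equivariance, it suffices to check this at a pure spinor.

On the standard transverse slice there, $f_2=z^2+4\operatorname{Pf}(y)$ with $y\in\Lambda^2\mathbb C^6$. So the ideal contains the $4\times4$ Pfaffians of $y$. These quadrics define the cone over $\operatorname{Gr}(2,6)$, and their threshold is $\min(6,15/2)>5$. Now apply (P).

For the last assertion, return to row (c). Let $W_c$ be the span of the maximal minors of $a$, which has type $\omega_3-\omega_4+2\omega_8$. The boundary $E_1+2W_c$ is lc by (C) and (P), and it has $\lambda=2\omega_3$. Applying Proposition 4.1(1) to this boundary and to $E_2-E_1$, we see that every component of $E_1\cup E_2$ has seminormal image.

The complement of the open $L$-orbit in $\mathfrak g_2$ is a divisor, because the generic stabilizer is reductive. Its components have independent weights, and the character group of $L$ has rank $2$. So this complement is $E_1\cup E_2$. Since $\overline{A_4+A_1}$ is a component of the boundary of $X$, it is the image of a component of $E_1\cup E_2$. ∎

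### 4.3. Three cuspidal cases

**Lemma 4.3.** *Let $\pi:Y\to X$ be a symplectic resolution of a normal orbit closure. Let $E$ be a reduced exceptional divisor and let $c<1$. If $F$ is an lc centre of $(Y,cE)$ of codimension $2$, then $\pi(F)$ has codimension $4$.*

*Proof.* The codimension is even, and it is at most $4$ by Lemma 3.1. Over an orbit of codimension $2$, the map $\pi$ is transversally a minimal resolution of a du Val singularity. There $E$ has normal crossings, so $(Y,cE)$ is klt. ∎

On $3\otimes3\otimes2$ and $\Lambda^26\otimes2$, the basic invariant is the discriminant of a binary cubic, namely the determinant or Pfaffian of the pencil. The map to binary cubics is smooth at the pencil $(1,J)$ with $J$ regular nilpotent, and at its skew-symmetric double. Near these points the invariant is a cusp $u^2+v^3$. So with coefficient $5/6$ it has an lc centre of codimension $2$.

**Proposition 4.4.** *In $E_7$ we have $D_4(a_1)\rightsquigarrow2A_2+A_1$. In $E_8$ we have $D_4(a_1)+A_1\rightsquigarrow2A_2+2A_1$ and $E_8(b_6)\rightsquigarrow D_7(a_2)$.*

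*Proof.* In row (k), take $\Delta=\frac56E_1$. By Lemma 4.3, the cuspidal centre maps onto an orbit closure of dimension $90$, which must be $\overline{2A_2+A_1}$. Apply Proposition 4.1(1).

In row (e), take $\Delta=\frac56E_2-4E_1$, so that $\lambda=\frac{11}3\omega_7$. The divisor $K_{Y/X}=4E_1+E_2$ has multiplicity $2$ along the cuspidal centre. Blowing up that centre therefore gives a divisor of log discrepancy $4$ over $X$. By Lemma 3.1 its image has codimension at most $8$, so it is $\overline{A_3+2A_1}$ or $\overline{2A_2+2A_1}$.

The image is seminormal. The first variety is not, because it has the unibranch non-normal singularity $m'$ of [FJLS]. So the image is the second.

For $E_8(b_6)$ we have $h=2\omega_4+2\omega_8$ and
$$\mathfrak g_2=\operatorname{Hom}(\mathbb C^4,\mathbb C^2\otimes\mathbb C^3)\oplus\mathbb C^4\ni(x,v).$$
Put $a=x(v)$, viewed as a map $\mathbb C^2\to\mathbb C^3$. For injective $x$, let $b_1,b_2:\mathbb C^3\to\mathbb C^2$ span the annihilator of the image of $x$, normalized by $b_1\wedge b_2=\Lambda^4x$. Let
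$$f=\operatorname{Gram}(b_1a,b_2a),$$
the Gram determinant for the quadratic form $\det$ on $\mathrm{Mat}_2$. It is quadratic in $\Lambda^4x$ and quartic in $a$. So it is a semi-invariant polynomial of bidegree $(12,4)$ in $(x,v)$, of weight $2\omega_8$. We show that $\Delta=\frac56\operatorname{div}f$ is lc.

Castle $x$. The exceptional divisor receives the coefficient $\frac53-2<0$, and we may discard it. By (H) we may assume $v\neq0$. Then $a$ is a free vector of the $4$-plane, and by (H) again we may assume $a\neq0$. So it suffices to work on
$$\{(a,b_1,b_2):a\ne0,\ \operatorname{tr}b_1a=\operatorname{tr}b_2a=0\}.$$

Now castle $a=\iota g$, and put $c_j=b_j\iota$. The boundary becomes
$$\tfrac23\operatorname{div}\det g+\tfrac56\operatorname{div}\operatorname{Gram}(c_1,c_2).$$
Here $c_1,c_2$ range over the hyperplane of $\mathrm{Mat}_2$ orthogonal to the adjugate $g^\#\ne0$. By (C) we may assume that they are independent.

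Their orthogonal plane contains $g^\#$. Let $\left(\begin{smallmatrix}r&s\\s&t\end{smallmatrix}\right)$ be its Gram matrix in a basis beginning with $g^\#$. Up to smooth maps, our pair is
$$\bigl(\mathbb C^3,\ \tfrac23\{r=0\}+\tfrac56\{rt=s^2\}\bigr).$$
This is the cone over a conic and a tangent line. Since $\frac23+\frac56=\frac32$ and the total degree is $\frac73\le3$, it is lc, and $\{r=s=0\}$ is an lc centre.

This centre is the set $\{\det g=\operatorname{Gram}(c_1,c_2)=0\}$. If $a$ has rank one, the possible planes $\iota$ form a $\mathbb P^1$. On it, $\operatorname{Gram}(c_1,c_2)$ is a form of degree $2$, so it has a zero. Hence the centre maps onto the locus $\operatorname{rk}a\le1$ in $\mathfrak g_2$, which has codimension $2$.

By Lemma 4.3, its image in $X$ has dimension $216$. The only orbit of that dimension below $E_8(b_6)$ is $D_7(a_2)$. Proposition 4.1(1) applies with $\lambda=\frac53\omega_8$. ∎

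## 5. Divisors in cotangent bundles

For a $B$-stable subspace $V\subset\mathfrak n$, put $H(V,\mu)=R\Gamma(G\times^BV,\mathcal L_\mu)$. Write $H(I;\mu)=H(\mathfrak n_I,\mu)$. If $\mu$ is dominant for the Levi factor of $P_I$, this is the cohomology of the corresponding vector bundle $\mathcal V_\mu$ on $Y_I$. We call it *acyclic* if it vanishes in positive degrees.

If a $B$-stable subspace $V'$ is obtained from $V$ by removing one root $\beta$, there is a triangle
$$H(V,\mu+\beta)\to H(V,\mu)\to H(V',\mu).\tag{1}$$

For $i\in I$, let $M$ be the connected component of $i$ in the diagram with the nodes of $I\setminus\{i\}$ deleted. Let $\omega_j^M$ be the fundamental weights of $M$, in the span of its roots. We use three known tools, all stated in [So1, §4].

- **Demazure's lemma.** Let $V$ be stable under the minimal parabolic subgroup of a simple root $\alpha$. If $(\mu,\alpha)=-1$, then $H(V,\mu)=0$. If $(\mu,\alpha)=-2$, then $H(V,\mu)\cong H(V,\mu+\alpha)[-1]$.
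- **Broer's vanishing theorem.** $H(I;\mu)$ is acyclic if $\mu$ is a dominant character of $P_I$.
- **Sommers' move at $i$.** Suppose that $M=A_{a+b-1}$ and $M\setminus\{i\}=A_{a-1}+A_{b-1}$. Let $i'$ be the mirror image of $i$ in $M$, and let $I'$ be $I$ with $i$ replaced by $i'$. Let $\mu$ be a character of $P_I$ with $(\mu,\alpha_i)=-r$, where $|r|\le|a-b|+1$. Then
$$H(I;\mu)\cong H\bigl(I';\,\mu+r(\omega_i^M+\omega_{i'}^M)\bigr).$$

In Sommers' move the new weight is $w_M\mu$, where $w_M$ is the longest element of the Weyl group of $M$. We need one further move.

**Lemma 5.1 (starred move).** *Let $M$ be $D_4$ or $D_5$, with $i$ its branch node. If $\mu$ is a character of $P_I$ with $(\mu,\alpha_i)=-1$, then $H(I;\mu)\cong H(I;\mu+2\omega_i^M)$.*

*Proof.* Let $J=I\setminus\{i\}$, and let $\rho:Y_I\to G\times^{P_J}\mathfrak p_J$ be the natural map. It is projective, and generically finite onto its image. The Gram determinant on $2\otimes Q_4$, respectively $3\otimes Q_4$, defines a $\rho$-exceptional lc divisor $D$ of weight $2\omega_i^M$.

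Relative to $\rho$, we have $\mathcal L_\mu\equiv\frac12D$, and $\mathcal L_\mu(-D)$ is ample. Since $K_{Y_I}=0$, Kawamata–Viehweg vanishing shows that neither bundle has higher direct images. Their direct images agree, because $D$ is covered by contracted curves on which $\mathcal L_\mu$ is negative. ∎

**Lemma 5.2.** *Suppose that all simple factors of the Levi of $P_I$ have type $A_1$ or $A_2$. Let $\mu$ be a character of $P_I$ with $(\mu,\beta)\ge-1$ for all positive roots $\beta$. Then $H(I;\mu)$ is acyclic.*

*Proof.* If $(\mu,\alpha_i)=-1$, then $\alpha_i$ has coefficient $1$ in the highest root of $M$. The assumption on the Levi then forces $M$ to have type $A$, so Sommers' move applies. The move raises $\mu$ within its Weyl group orbit. It preserves both hypotheses, since $w_M$ permutes the positive roots outside $M$. After finitely many moves, $\mu$ is dominant. ∎

**Proposition 5.3.** *In each row of Table 3 we have $O\rightsquigarrow O'$. The first row is in $E_7$ and the others are in $E_8$.*

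**Table 3.**

| $O$ | $O'$ | $I;\ i$ | $U$ | $\mu$ | Moves | Result |
|---|---|---|---|---|---|---|
| $E_7(a_3)$ | $D_6$ | 1467; 4 | $2\otimes Q_4$ | $2(\omega_4-\omega_1-\omega_6)$ | $1,6,7,4,5,3$ | $(1246;2\omega_1)$ |
| $E_8(a_3)$ | $E_7$ | 14678; 4 | $2\otimes Q_4$ | $2(\omega_4-\omega_1-\omega_6)$ | $1,6,7,8,4,5,3,6,4,2,5,7$ | $(13468;2\omega_8)$ |
| $E_8(a_5)$ | $D_7$ | 146; 4 | $2\otimes Q_4$ | $2(\omega_4-\omega_1-\omega_6)$ | $1,6,4,3,5,7$ | $(468;2\omega_8)$ |
| $E_8(a_4)$ | $E_8(b_4)$ | 1468; 6 | $\mathrm{Mat}_2$ | $2\omega_6-\omega_4-\omega_8$ | $8,4^*,1,6,4,5,7,3,5,2,3$ | $(1457;\omega_1)$ |
| $E_8(a_5)$ | $E_8(b_5)$ | 468; 6 | $\mathrm{Mat}_2$ | $2\omega_6-\omega_4-\omega_8$ | $8,4^*,6,7,4,5,3$ | $(147;\omega_1)$ |
| $E_8(b_4)$ | $E_8(a_5)$ | 1478; 8 | $1$ | $2\omega_8-\omega_7$ | $7,4,1,5,4,3,5,7,8$ | $(4678;\omega_8)$ |
| $E_8(b_6)$ | $A_7$ | 36; 3 | $2\otimes Q_6$ | $2(\omega_3-\omega_6)$ | $6,3,5$ | $(48;2\omega_8)$ |
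| $E_8(b_6)$ | $E_6(a_1)+A_1$ | 48; 4 | $2\otimes3\otimes4$ | $\omega_4-3\omega_8$ | $8,4,5$ | $(36;\omega_6)$ |

*Proof.* In each row, $O$ is even, and the Levi factor of $P_I$ is conjugate to that of its Jacobson–Morozov parabolic. The degree of $Y_I\to\overline O$ depends only on this conjugacy class [BM], so the map is birational.

The module $U$ is the summand of $\mathfrak n_I/[\mathfrak n_I,\mathfrak n_I]$ containing $\alpha_i$. Its basic invariant has weight $\mu$ and defines a divisor $E\subset Y_I$.

The divisor $E$ is lc, hence seminormal. Except in the last row, this is (Q5). In the last row, the invariant has degree $3$ in the maximal minors of a $4\times6$ matrix. Under $\operatorname{Gr}(4,6)=\operatorname{Gr}(2,6)$ it corresponds to the invariant of $2\otimes2\otimes3=Q_4\otimes3$, so (C) applies.

The image of $E$ is the closure of the orbit induced from the codimension two orbit below the Richardson orbit of $M$. That orbit is $[3,2^2,1]$ in $D_4$, $[2,1^2]$ in $A_3$, $0$ in $A_1$, $[3,2^2,1^3]$ in $D_5$, and $A_4+A_1$ in $E_7$. In each row the induction tables give $O'$.

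The listed moves carry $(I;\mu)$ to the dominant weight shown. So $H^1(Y_I,\mathcal O(-E))=0$, and Lemma 2.1 applies. ∎

For illustration, the chain in the fifth row is
$$\begin{aligned}
&(468;\,2\omega_6-\omega_4-\omega_8)\to(467;\,\omega_6+\omega_7-\omega_4)\to(467;\,\omega_4-2\omega_6+\omega_7)\\
&\to(457;\,2\omega_5-\omega_4-\omega_7)\to(457;\,\omega_5-\omega_4+\omega_7)\to(357;\,\omega_3-\omega_5+\omega_7)\\
&\to(347;\,\omega_4-\omega_3)\to(147;\,\omega_1).
\end{aligned}$$

## 6. The orbits induced from $2A_2+A_1$ in $E_6$

**Proposition 6.1.** *We have $E_7(a_5)\rightsquigarrow A_5+A_1$ in $E_7$, and $E_8(b_5)\rightsquigarrow E_6+A_1$ in $E_8$.*

*Proof.* The Jacobson–Morozov resolution is $Y_I$, with $I=47$ in $E_7$ and $I=478$ in $E_8$. The summand $U$ at node $4$ is the space $3\otimes3\otimes2$ of pencils of $3\times3$ matrices. Let $F\subset Y_I$ be the scheme where the binary cubic $\det(sM_1+tM_2)$ is a cube.

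The map from $U$ to binary cubics is smooth away from two loci. These are the singular pencils, of codimension $4$, and the pencils with a member of rank at most $1$, of codimension $3$. So $F$ has codimension $2$, and the Hilbert–Burch resolution of the twisted cubic cone pulls back to a resolution
$$0\to\mathcal V_{2\gamma+\delta}\to\mathcal V_{2\gamma}\to\mathcal I_F\to0.$$
Here $\gamma=\omega_2-\omega_7$ is the highest root of $E_6$, and $\delta=\gamma-\alpha_2$.

Thus $F$ is Cohen–Macaulay and generically reduced, hence reduced. The discriminant is generically a cusp along each component of $F$. So $F$ is a union of lc centres for the coefficient $5/6$, and it is seminormal by (Q4) and (Q5).

Apply Lemma 4.3 to the normal variety $\overline{D_4(a_1)}$ in $E_6$. It shows that the image of $F$ is the closure of the orbit induced from the $54$-dimensional orbit $2A_2+A_1$. The induced orbit is $A_5+A_1$ in $E_7$ and $E_6+A_1$ in $E_8$.

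By Lemma 2.1, it suffices to show that both vector bundles are acyclic. By (1) with $\beta=\alpha_2$, it suffices to show that $H(I\cup\{2\};\,p\gamma+q\delta)$ is acyclic for
$$(p,q)=(2,0),\ (3,-1),\ (2,1),\ (3,0).$$
In $E_8$ we apply the following moves.

| Move | Nodes | $\gamma$ | $\delta$ |
|---|---|---|---|
| start | 2478 | $\omega_2-\omega_7$ | $\omega_4-\omega_2-\omega_7$ |
| 7 | 2458 | $\omega_2-\omega_4+\omega_5-\omega_8$ | $\omega_5-\omega_2-\omega_8$ |
| 8 | 2456 | $\omega_2-\omega_4+\omega_6$ | $\omega_6-\omega_2$ |
| 4 | 1256 | $\omega_1-\omega_5+\omega_6$ | $\omega_6-\omega_2$ |
| 2 | 1356 | $\omega_1-\omega_5+\omega_6$ | $\omega_3-\omega_1-\omega_5+\omega_6$ |
| 5 | 1236 | $\omega_1+\omega_2-\omega_3$ | $\omega_2-\omega_1$ |
| 3 | 1256 | $\omega_5-\omega_6$ | $\omega_2-\omega_1$ |
| 1 | 2456 | $\omega_5-\omega_6$ | $\omega_4-\omega_5$ |
| 6 | 2458 | $\omega_8$ | $\omega_4-\omega_5$ |
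| 5 | 2478 | $\omega_8$ | $\omega_7-\omega_8$ |

In $E_7$, the moves $7,4,2$ carry $(\gamma,\delta)$ to $(\omega_1,\omega_3-\omega_1)$. Every move has $\{a,b\}=\{1,3\}$ and $r\in\{p,q,p+q\}$, so it is allowed.

In both types, the four weights become $2\theta$, $2\theta+\alpha$, $3\theta-\alpha$ and $3\theta$. Here $\theta$ is the highest root and $\alpha$ is the simple root with $(\theta,\alpha)=1$. Three of these weights are dominant, and Lemma 5.2 applies to $2\theta+\alpha$. ∎

## 7. The orbits $D_4+A_1$ and $D_4$ in $E_7$

In this section $G$ has type $E_7$. Choose coordinates on the subsystem $D_6$ so that
$$\alpha_7=\epsilon_1-\epsilon_2,\quad\alpha_6=\epsilon_2-\epsilon_3,\quad\alpha_5=\epsilon_3-\epsilon_4,\quad\alpha_4=\epsilon_4-\epsilon_5,\quad\alpha_2=\epsilon_5-\epsilon_6,\quad\alpha_3=\epsilon_5+\epsilon_6.$$
Fix an integer $k\ge0$. For $m\in\mathbb Z^3$ with even sum, put $|m|=\sum|m_a|$ and
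$$[m]=\sum m_a\epsilon_a+k\omega_1=\Bigl(k-\tfrac12\sum m_a\Bigr)\omega_1+m_3\omega_5+(m_2-m_3)\omega_6+(m_1-m_2)\omega_7 .$$

**Lemma 7.1.** *Let $m$ be a partition with $|m|+2\max(0,2-m_3)\le8+2k$. Then $\mathcal V_{[m]}$ is acyclic on $Y_{15}$.*

*Proof.* Write $H(\nu)=H(1567;[\nu])$.

*Step 1. If $\nu$ is a partition with $|\nu|\le8+2k$, then $H(\nu)$ is acyclic.*

Put $j=|\nu|/2-k\le4$. Apply the moves at $1,5,6$ in turn, stopping as soon as the weight is dominant. They give
$$\begin{aligned}
2567&:\ j\omega_2+(\nu_3-j)\omega_5+(\nu_2-\nu_3)\omega_6+(\nu_1-\nu_2)\omega_7,\\
1267&:\ (j-\nu_3)\omega_1+\nu_3\omega_2+(\nu_2-j)\omega_6+(\nu_1-\nu_2)\omega_7,\\
1237&:\ (\nu_2-\nu_3)\omega_1+(\nu_2+\nu_3-j)\omega_2+(j-\nu_2)\omega_3+(\nu_1-j)\omega_7 .
\end{aligned}$$
In the last weight, the coefficients of $\omega_2$ and $\omega_7$ add up to $2k$. If one of them is $-r<0$, then $r\le j-\nu_2$. The move at that node adds $r(\omega_2+\omega_6-\omega_3-\omega_7)$, respectively $r(\omega_4+\omega_7-\omega_2-\omega_3)$, and gives a dominant weight. All these moves have $\{a,b\}=\{1,4\}$ and $0<r\le4$.

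*Step 2.* We adapt the induction of [Br1] to the root system $C_3$ in $\mathbb Z^3$, with simple roots $\epsilon_1-\epsilon_2$, $\epsilon_2-\epsilon_3$ and $2\epsilon_3$. Suppose that $|\nu|\le8+2k$ and that all pairings of $\nu$ with positive coroots of $C_3$ are at least $-2$. Let $N(\nu)$ be the number of these pairings equal to $-2$. We claim that
$$H^i(\nu)=0\quad\text{for }i>N(\nu).$$

Each simple root $\sigma$ of $C_3$ is the weight of a divisor $D_\sigma\subset Y_{1567}$. The equations are $x_{\alpha_7}$, $x_{\alpha_6}$, and the quadratic form on the span of the roots $\epsilon_3\pm\epsilon_b$ with $b\ge4$. We have
$$H(D_\sigma,[\nu])\cong\begin{cases}0&\text{if }\langle\nu,\sigma^\vee\rangle=-1,\\ H(D_\sigma,[\nu+\sigma])[-1]&\text{if }\langle\nu,\sigma^\vee\rangle=-2.\end{cases}\tag{2}$$

For the first two roots, (2) is Demazure's lemma. For $\sigma=2\epsilon_3$, resolving the quadric cone gives $H(D_\sigma,[\nu])=H(V,[\nu])$, where $V=\mathfrak n_{167}\oplus\mathfrak g_{\epsilon_3+\epsilon_4}$. Demazure's lemma applies to $V$ and $\alpha_5$. It gives $0$ if $\nu_3=-1$, and $H(V,[\nu]+\alpha_5)[-1]$ if $\nu_3=-2$.

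In the second case, $H(167;[\nu]+\alpha_5)=0$ by Demazure's lemma for $\alpha_4$. So (1) gives $H(V,[\nu]+\alpha_5)\cong H(V,[\nu+\sigma])$. This proves (2).

We prove the claim by descending induction in the dominance order on the finite set of admissible $\nu$. Step 1 covers dominant $\nu$. Otherwise, choose a simple root $\sigma$ whose coroot pairs negatively with $\nu$.

- If the pairing is $-1$, then $H(\nu)\cong H(s_\sigma\nu)$ by (2), and $N(s_\sigma\nu)=N(\nu)$.
- If the pairing is $-2$, then $s_\sigma\nu=\nu+2\sigma$ and the midpoint $\nu+\sigma$ are both admissible, with $N\le N(\nu)-1$. By (2), $H^i(\nu)$ vanishes as soon as $H^i(\nu+\sigma)$, $H^{i-1}(\nu+\sigma)$ and $H^i(\nu+2\sigma)$ vanish.

This proves the claim.

*Step 3.* The Koszul complex of $\mathfrak n_{15}\subset\mathfrak n_{1567}$ has weights $[m+s]$, with $s$ as follows.

| Homological degree $q$ | $s$ |
|---|---|
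| 0 | $(0,0,0)$ |
| 1 | $(1,-1,0)$, $(0,1,-1)$, $(1,0,-1)$ |
| 2 | $(1,0,-1)$, $(2,-1,-1)$, $(1,1,-2)$ |
| 3 | $(2,0,-2)$ |

In each case $|m+s|\le|m|+2\max(0,2-m_3)$, all pairings are at least $-2$, and $N(m+s)\le q$. The lemma follows from Step 2. ∎

The map $Y_{15}\to\overline{D_5(a_1)+A_1}$ is the Jacobson–Morozov resolution. The summand of $\mathfrak n_{15}$ at node $5$ is $3\otimes Q_6$. Let $\Gamma$ be the Gram matrix of the three vectors.

The zero fibre of $\Gamma:3\otimes Q_6\to S^2\mathbb C^3$ has two components, each of dimension $12$, so $\Gamma$ is flat. It is smooth wherever the three vectors are independent. The $\mathfrak{so}_{12}$-component $x$ of an element of $\mathfrak n_{15}$ satisfies $x^3=0$ and $\operatorname{rk}x^2=\operatorname{rk}\Gamma$. If the vectors are independent, then $\operatorname{rk}x=6$.

**Proposition 7.2.** *In $E_7$ we have $D_5(a_1)+A_1\rightsquigarrow D_4+A_1$.*

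*Proof.* Let $F=\{\operatorname{rk}\Gamma\le1\}\subset Y_{15}$, and take $k=0$. By flatness, the resolution of the Veronese cone pulls back to
$$0\to\mathcal V_{[3,3,2]}\to\mathcal V_{[3,2,1]}\to\mathcal V_{[2,2,0]}\to\mathcal I_F\to0 .$$
Lemma 7.1 gives $H^1(\mathcal I_F)=0$.

The scheme $F$ is Cohen–Macaulay of codimension $3$. It is smooth except where $\Gamma=0$ or the vectors are dependent. These loci meet $F$ in codimension at least $5$ in $Y_{15}$, so $F$ is normal.

The image of $F$ is the closure of the orbit induced from $[3,2^4,1]$ in $D_6$, which is $D_4+A_1$. Apply Lemma 2.1. ∎

**Proposition 7.3.** *In $E_7$, if $\overline{D_5(a_1)+A_1}$ and $\overline{D_4(a_1)}$ are normal, then so is $\overline{D_4}$.*

*Proof.* Let $F=\{\Gamma=0\}\subset Y_{15}$. It is a reduced local complete intersection.

*Step 1. Every section of $\mathcal L_{\omega_1}$ on $F$ extends to $Y_{15}$.*

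Take $k=1$. In degrees $1,\dots,6$, the twisted Koszul complex of $F$ has terms $\mathcal V_{[m]}$ with $m$ equal to
$$(2,0,0);\quad(3,1,0);\quad(4,1,1),\ (3,3,0);\quad(4,3,1);\quad(4,4,2);\quad(4,4,4).$$
All but the last are acyclic by Lemma 7.1. It remains to show that $H^6(15;\nu)=0$ for $\nu=4\omega_5-5\omega_1$.

Let $\beta=\alpha_1+\alpha_3+\alpha_4+\alpha_2$ and $V=\mathfrak n_5\oplus\mathfrak g_\beta$. Then $G\times^{P_{125}}V$ is a blow-up with smooth centre of both $Y_{15}$ and $Y_{25}$. So $H(15;\nu)=H(V,\nu)$, and
$$H(V,\nu+5\beta)=H(25;\,5\omega_2-\omega_5)\cong H(24;\,2\omega_2+\omega_4),$$
which is acyclic.

By (1), $H(V,\nu)$ is built from this complex and the complexes $H(5;\nu+t\beta)$ for $0\le t\le4$. By Bott's theorem for $A_4$, the latter are $H(5;2\omega_5)[t-4]$ for $t=0,1$, and zero otherwise. Hence $H^i(15;\nu)=0$ for $i>4$.

*Step 2.* For an invariant closed subvariety $Z\subset\mathfrak{so}_{12}$, put $Y(Z)=G\times^{P_1}(Z+\mathfrak n_1)$. Let $Z^\pm$ be the closures of the two orbits $[2^6]$, labelled so that $Y_{13}$ resolves $Y(Z^+)$ and $Y_{12}$ resolves $Y(Z^-)$. Then $F$ maps onto $Y(Z^+\cup Z^-)$. We claim that every section of $\mathcal L_{\omega_1}$ on $Y(Z^+)$ extends to $Y(Z^+\cup Z^-)$.

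The varieties $Z^\pm$ are normal [He], and
$$\mathbb C[Z^\pm]=\bigoplus_{a\ge b\ge c\ge0}V_{(a,a,b,b,c,\pm c)}.$$
The ideal of $Z^+$ in $Z^+\cup Z^-$ embeds in $\mathbb C[Z^-]$. It contains all summands with $c>0$, because these do not occur in $\mathbb C[Z^+]$. It also vanishes on the common boundary $Z^+\cap Z^-$. So it equals the sum of the summands with $c>0$.

This ideal is the derived direct image of the Pfaffian ideal on $Y_{12}$, which has weight $2\omega_2-2\omega_1$. The obstruction to extending a section therefore lies in
$$H^1(12;\,2\omega_2-\omega_1)\cong H^1(27;\,\omega_2+\omega_7)=0.$$

*Step 3.* Let $q(x)=\operatorname{tr}x^6$ in the $56$-dimensional representation. Its gradient $\mathfrak g\to\mathfrak g$ is equivariant of degree $5$. In the grading defined by $\omega_1+\omega_5$, the top piece is the highest root space, in degree $5$. So the gradient maps $\mathfrak n_{15}$ into the highest root space. It thus defines a map $s:\mathcal L_{\omega_1}\to\mathcal O$ on the image of $Y_{15}$ in $G\times^{P_1}\mathfrak p_1$. This image contains $Y(Z^+)$.

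The map $s$ is nonzero on $Y(Z^+)$. Indeed, on $G_2\subset D_4$ the polynomial $q$ restricts to $6\operatorname{tr}_7x^6$, a basic invariant of $G_2$. By [Ko], its differential is nonzero at a regular nilpotent element of $G_2$, and such an element lies in the orbit $D_4$.

Now $Y_{13}$ is the Jacobson–Morozov resolution of $\overline{D_4}$. It has the semi-invariants $x_{\alpha_1}$ and $\operatorname{Pf}$, of weights $2\omega_1-\omega_3$ and $2\omega_3-3\omega_1$. Comparing weights, we find that $s$ is a nonzero multiple of $x_{\alpha_1}^2\operatorname{Pf}$ on $Y_{13}$.

*Step 4.* Let $\phi\in\mathbb C[Y_{13}]$. We must show that $\phi$ comes from a polynomial on $\mathfrak g$.

The divisor $\{x_{\alpha_1}=0\}$ is a $\mathbb P^1$-bundle over $Y_3$, which resolves the normal variety $\overline{D_4(a_1)}$. After subtracting a polynomial, we may therefore assume that $x_{\alpha_1}$ divides $\phi$.

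The quotient is a section of $\mathcal L_{2\omega_1-\omega_3}$. This bundle is negative on the curves contracted by $Y_{13}\to Y(Z^+)$, and these curves cover $\{\operatorname{Pf}=0\}$. So the quotient is divisible by $\operatorname{Pf}$. The next quotient is a section of $\mathcal L_{\omega_3-\omega_1}$, which is negative on the fibres of the $\mathbb P^1$-bundle. So it is divisible by $x_{\alpha_1}$. Hence
$$\phi=s\psi,\qquad\psi\in H^0(Y_{13},\mathcal L_{\omega_1})=H^0(Y(Z^+),\mathcal L_{\omega_1}).$$

Extend $\psi$ by Step 2, pull it back to $F$, and extend it by Step 1 to a section $\tilde\psi$ on $Y_{15}$. The function $s\tilde\psi$ comes from a polynomial on $\mathfrak g$, because $\overline{D_5(a_1)+A_1}$ is normal. That polynomial restricts to $\phi$. ∎

## 8. Proof of Theorem 1

By (Q1), we need only prove that the unlisted orbit closures are normal. Start with the orbits in (Q2), and read each table below from top to bottom, and each row from left to right. The hypotheses of every step are supplied by earlier entries.

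Each orbit treated by Corollary 3.2 has codimension $2$ in the closure of an earlier orbit. By (Q3), each of its two-dimensional slices, if it has any, is a du Val singularity and so is normal.

**Type $E_7$.**

| Orbits | Reason |
|---|---|
| $D_6$ | 5.3 |
| $E_7(a_4)$, $A_6$, $D_5+A_1$, $E_7(a_5)$, $D_5$, $E_6(a_3)$, $A_5'$, $D_5(a_1)+A_1$, $D_5(a_1)$, $A_4+A_2$, $A_4+A_1$ | 3.2 |
| $A_5+A_1$ | 6.1 |
| $D_4+A_1$ | 7.2 |
| $A_3+A_2+A_1$ | 3.2 |
| $D_4(a_1)$ | 4.2 |
| $D_4$ | 7.3 |
| $2A_2+A_1$ | 4.4 |
| $2A_2$, $A_2+3A_1$ | 4.2 |
| $A_2+2A_1$ | 3.2 |
| $A_2+A_1$, $4A_1$, $A_2$ | 4.2 |
| $(3A_1)'$ | 3.2 |

These 25 orbits and the 10 in (Q2) are all 35 unlisted orbits.

**Type $E_8$.**

| Orbits | Reason |
|---|---|
| $E_7$, $E_8(b_4)$, $E_8(a_5)$, $D_7$, $E_8(b_5)$ | 5.3 |
| $E_8(a_6)$ | 3.2 |
| $E_6+A_1$ | 6.1 |
| $E_8(b_6)$ | 3.2 |
| $A_7$, $E_6(a_1)+A_1$ | 5.3 |
| $D_7(a_2)$ | 4.4 |
| $D_5+A_2$, $A_6+A_1$ | 3.2 |
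| $E_8(a_7)$, $A_4+A_3$, $A_4+A_2+A_1$ | 4.2 |
| $A_4+A_2$, $A_4+2A_1$ | 3.2 |
| $2A_3$, $A_4+A_1$, $D_4(a_1)+A_2$ | 4.2 |
| $A_3+A_2+A_1$ | 3.2 |
| $D_4(a_1)+A_1$ | 4.2 |
| $2A_2+2A_1$ | 4.4 |
| $2A_2$ | 4.2 |
| $A_2+3A_1$ | 3.2 |
| $A_2+2A_1$, $A_2+A_1$, $4A_1$, $A_2$ | 4.2 |
| $3A_1$ | 3.2 |

These 31 orbits and the 8 in (Q2) are all 39 unlisted orbits. ∎
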